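\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ctop}{\mathcal{C}^{\mathrm{top}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tr}{\operatorname{tr}}
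\newcommand{\tW}{\widetilde{W}}

\begin{document}
\title[Concordance rigidity for fibered knots]{On concordance rigidity for fibered knots and their satellites}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fibered knots of genus at least two whose Alexander polynomials are irreducible and have no multiplicative relations among their roots, other than those forced by symmetry. We show that if two such knots are topologically concordant, then their closed monodromies are conjugate, so their $0$--surgeries are homeomorphic. Rigidity of this kind was known under a ribbon hypothesis, by work of Casson--Gordon and Miyazaki; we assume nothing about the concordance. We also show that a concordance relation among satellites of such knots, for slice patterns of nonzero winding number, forces homeomorphisms between the $0$--surgeries of the companions. This gives a general criterion for the linear independence of knots and their cables.
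\end{abstract}
\maketitle

\section{Introduction}

Oriented knots in $S^3$ are \emph{topologically concordant} when they cobound a locally flat annulus in $S^3\times[0,1]$. A knot which is topologically concordant to the unknot $U$ is \emph{topologically slice}. Under connected sum, the concordance classes form an abelian group $\Ctop$. It is a quotient of the smooth concordance group, so all our results also hold for smooth concordance. We write $M_K$ for the oriented $3$--manifold obtained by $0$--surgery on $K$. A \emph{pattern} is a knot $P$ in a solid torus, and its class in the first homology of the solid torus is its \emph{winding number}. Tying the solid torus into a \emph{companion} $K$ produces the \emph{satellite} $P(K)$.

A basic problem is to decide when knots and their satellites are linearly independent. In the smooth category, Feller--Park--Ray~\cite{FPR19} did this for many families using the Upsilon invariant, and further families were treated in~\cite{Che20,HPC21,DHMS22}. In the topological category, signatures and von Neumann $\rho$--invariants~\cite{COT03,CK08} have been the main tools. These methods extract numerical invariants from a knot, and they succeed for companions and patterns on which those invariants can be controlled.

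For fibered knots, one expects concordance to remember far more. Casson and Gordon~\cite{CG83} proved that the closed monodromy of a fibered homotopy ribbon knot extends over a handlebody. Miyazaki~\cite[Theorem 5.5]{Miy94} deduced that two fibered knots $K$ and $J$ with irreducible Alexander polynomials are isotopic if $K\#-J$ is homotopy ribbon. This circle of ideas has many consequences that are conditional on the slice--ribbon conjecture~\cite{Bon83,Bak16,AT16}, and recent work on ribbon concordance of fibered knots includes~\cite{BHS26}. The ribbon hypothesis is used to make the knot group surject onto the group of the disk exterior. Our goal is to recover the closed monodromy without it, for the following class of knots.

\begin{definition}
A monic reciprocal polynomial in $\Z[t]$ of degree $2g\geq4$ is \emph{nonresonant} if it is irreducible and its roots are $\lambda_1^{\pm1},\dots,\lambda_g^{\pm1}$, with $\lambda_1,\dots,\lambda_g$ multiplicatively independent. An orientation-preserving homeomorphism of a closed connected surface is \emph{nonresonant} if its characteristic polynomial on first homology is. A fibered knot is \emph{nonresonant} if its Alexander polynomial is.
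\end{definition}

The condition holds whenever the Galois group is as large as possible for a reciprocal polynomial (Observation~\ref{obs:galois}). For example, $6_2$, $6_3$, $7_6$ and $7_7$ are nonresonant. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $K$ and $J$ be nonresonant fibered knots. If $K$ and $J$ are topologically concordant, then there is an orientation-preserving homeomorphism $M_K\to M_J$ which preserves the homology class of the meridian.
\end{theorem}

Equivalently, the closed monodromies are conjugate. In particular, the hyperbolic volume of $M_K$ and the stretch factor of the closed monodromy are concordance invariants within this class. We know of no earlier result which recovers a monodromy from an arbitrary concordance, even a smooth one. Theorem~\ref{thm:main} is a converse to the Akbulut--Kirby conjecture, which predicted that knots with homeomorphic $0$--surgeries are concordant. That conjecture is false in the smooth category~\cite{Yas15,MP18,KM26}, even for linearly independent pairs of topologically slice knots~\cite{FPR19}.

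The same argument applies to connected sums of satellites.

\begin{theorem}\label{thm:satellites}
Let $K_1,\dots,K_r$ be nonresonant fibered knots, and let $P_1,\dots,P_r$ be patterns with winding numbers $w_i\neq0$. Suppose that $\#_iP_i(K_i)$ and $\#_iP_i(U)$ are topologically slice. Then there is an involution $i\mapsto i'$ of $\{1,\dots,r\}$ such that $|w_i|=|w_{i'}|$ and $M_{K_i}\cong-M_{K_{i'}}$ for all $i$, and $w_i$ is even whenever $i=i'$.
\end{theorem}

\begin{corollary}\label{cor:independent}
Let $\mathcal S$ be a set of nonresonant fibered knots whose $0$--surgeries are pairwise non-homeomorphic and admit no orientation-reversing homeomorphism. For each $K\in\mathcal S$ and $w\geq1$, let $P_{K,w}$ be any pattern of winding number $w$ such that $P_{K,w}(U)$ is topologically slice. Then the knots $P_{K,w}(K)$ are linearly independent in $\Ctop$.
\end{corollary}

No invariant of the patterns enters, and the companions may all be algebraically concordant.

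\begin{corollary}\label{cor:example}
There are infinitely many genus two fibered knots $K_n$, all with the Seifert form of $6_2$, such that the cables $(K_n)_{p,1}$, for all $n$ and all $p\geq1$, are linearly independent in $\Ctop$.
\end{corollary}

These results follow from a theorem about $4$--manifolds, of the type that occurs in Kawauchi's $\widetilde H$--cobordism~\cite{Kaw76}.

\begin{theorem}\label{thm:cobordism}
Let $W$ be a compact, connected, oriented topological $4$--manifold, and let $\phi\colon\pi_1W\to\Z$ be an epimorphism with $H_*(W;\Q(t))=0$. Suppose that each boundary component $M_i$ is the mapping torus of a nonresonant homeomorphism, and that $\phi$ restricts on $M_i$ to $w_i>0$ times the class of the fibration. Then there is an involution $i\mapsto i'$ such that
\begin{enumerate}
\item $w_i=w_{i'}$, and $w_i$ is even whenever $i=i'$;
\item there is an orientation-reversing homeomorphism $M_i\to M_{i'}$ preserving $\phi$.
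\end{enumerate}
\end{theorem}

The proof has three parts. In Section~\ref{sec:twisted} we show that the cohomology of a fiber, with the skew field coefficients of~\cite{COT03}, is simple under the monodromy. We then show that it remembers the image of the fiber group in a nilpotent group. In Section~\ref{sec:characters} we show that certain algebraic correspondences between character varieties must be isomorphisms, because they have no divisor along which to branch or blow up. The model here is the classical fact that algebraic solutions of Mahler equations are rational~\cite{Nis96}; for once-punctured tori, invariant curves in character varieties were excluded by Cantat--Loray~\cite{CL09}. In Section~\ref{sec:cobordisms} we construct such a correspondence from $W$, using a version of the $T^1$--lifting argument of Ran and Kawamata~\cite{Kaw92}. A theorem of March\'e--Simon~\cite{MS21} then turns it into a homeomorphism. Section~\ref{sec:satellites} contains the applications to knots.

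Our method sees the closed fiber and not the binding, so its conclusion is weaker than Miyazaki's. For instance, it does not separate the knots of Abe--Tagami~\cite{AT16}, which share a $0$--surgery. We leave the following open.

\begin{question}
Are topologically concordant nonresonant fibered knots isotopic?
\end{question}

\section{Preliminaries}

\subsection*{Nonresonant homeomorphisms}

\begin{observation}\label{obs:galois}
A monic reciprocal polynomial $\Delta\in\Z[t]$ of degree $2g\geq4$ whose Galois group has order $2^gg!$ is nonresonant.
\end{observation}

\begin{proof}
The Galois group is the full group of signed permutations of the roots, so $\Delta$ is irreducible and not cyclotomic. Apply the automorphism which inverts only $\lambda_i$ to a relation $\prod_j\lambda_j^{n_j}=1$. This gives $\lambda_i^{2n_i}=1$, so $n_i=0$.
\end{proof}

For $g=2$, write $\Delta(t)=t^2q(t+t^{-1})$. The Galois group has order $8$ if $q$ is irreducible and $\Delta(1)\Delta(-1)$ is not a square in the splitting field of $q$. For $6_2,6_3,7_6,7_7$, the discriminant of $q$ is $5,-3,5,-3$, and $\Delta(1)\Delta(-1)$ is $-11,13,-19,21$.

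\begin{lemma}\label{lem:nonresonant}
Let $\varphi$ be a nonresonant homeomorphism.
\begin{enumerate}
\item Every nonzero power of $\varphi$ is nonresonant.
\item No essential simple closed curve is periodic under $\varphi$, up to isotopy. Hence $\varphi$ is pseudo-Anosov.
\item If $\psi$ is an orientation-preserving homeomorphism with the same characteristic polynomial, and $\psi^n$ is isotopic to $\varphi^n$ for some $n\geq1$, then $\psi$ is isotopic to $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $\lambda_i^{\pm n}$ are distinct and Galois conjugate, which gives (1). A periodic curve would give a proper nonzero subspace of rational homology invariant under a power of $\varphi$, which gives (2). In (3), both maps commute with $\varphi^n$, so they have the same eigenvectors on homology. The corresponding eigenvalues are roots of the same polynomial and have equal $n$th powers, so they agree. Both maps also preserve the foliations of $\varphi^n$ and stretch them by the same factor, so $\psi\varphi^{-1}$ has finite order. The Torelli group is torsion-free~\cite{FM12}, so $\psi\varphi^{-1}$ is trivial.
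\end{proof}

\subsection*{Character varieties}
Let $F$ be a closed, connected, oriented surface of genus $g\geq2$. Write $R=\operatorname{Hom}(\pi_1F,\SL(\C))$ and $\X=R/\!/\SL(\C)$. Let $R^{\irr}$ and $\X^{\irr}$ be the loci of irreducible representations, and let $\widehat\OO$ be the completed local ring of $R$ at the trivial representation. We collect the facts that we use.

\begin{proposition}\label{prop:facts}
\leavevmode
\begin{enumerate}
\item \cite{Sim94,BS23} The varieties $R$ and $\X$ are irreducible and normal, of dimensions $6g-3$ and $6g-6$. In particular, $\widehat\OO$ is a normal domain. The locus $\X^{\irr}$ is smooth, its complement has codimension at least two, and $R^{\irr}\to\X^{\irr}$ is a principal $\mathrm{PGL}_2(\C)$--bundle.
\item \cite{Gol84} The pairing $\langle\tr(\xi\cup\eta),[F]\rangle$ on $H^1(F;\mathfrak{sl}_2)$ is a symplectic form on $\X^{\irr}$.
\item \cite{PS00,CM12} To a multicurve, associate the product of the trace functions of its components. These functions, indexed by isotopy classes of multicurves with essential components, form a basis of $\C[\X]$.
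\item \cite{MS21} The automorphism group of the variety $\X$ is $H^1(F;\Z/2)\rtimes\operatorname{Mod}^{\pm}(F)$, where for $g=2$ the extended mapping class group is replaced by its quotient by the hyperelliptic involution.
\end{enumerate}
\end{proposition}

\begin{lemma}[{\cite[Lemma 1.5]{Nor83}}]\label{lem:nori}
Let $p\colon X\to Y$ be a dominant morphism of smooth connected complex varieties with connected general fiber $C$. Suppose that, outside a subset of $Y$ of codimension two, every fiber contains a point at which $p$ is a submersion. Then $\pi_1C\to\pi_1X\to\pi_1Y\to1$ is exact.
\end{lemma}

\subsection*{Duality}
A \emph{rational nilpotent group} is the exponential of a finite-dimensional nilpotent Lie algebra over $\Q$. The \emph{rational closure} of a subgroup is the smallest rational nilpotent subgroup containing it. The group ring $\C\Gamma$ of a rational nilpotent group is an Ore domain, and we denote its skew field of fractions by $\K(\Gamma)$.

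Let $(W,\phi)$ be as in Theorem~\ref{thm:cobordism}. Let $\tW$ be the infinite cyclic cover, with deck transformation $t$ and fundamental group $\pi$. Its rational homology is finite-dimensional, and $\partial\tW=F\times\R$, where $F$ is a disjoint union of fibers. Let $\Gamma_k$ be the rational Malcev completion of the maximal $k$--step nilpotent quotient of $\pi$. It is finite-dimensional because $H_1(\pi;\Q)$ is. We call a $\C\pi$--module \emph{unipotent} if it is a finite iterated extension of copies of the trivial module $\C$.

\begin{lemma}\label{lem:duality}
Let $N$ be a unipotent module, or let $N=\K(\Gamma_k)$. Poincar\'e duality on $F$ carries the image of $H^1(\tW;N)\to H^1(F;N)$ onto the kernel of $H_1(F;N)\to H_1(\tW;N)$.
\end{lemma}

\begin{proof}
The two ends of $\tW$ determine a class $\nu\in H_3(\tW,\partial\tW)$ with $\partial\nu=[F]$. By the exact sequence of the pair, it suffices to show that $\cap\,\nu\colon H^*(\tW,\partial\tW;N)\to H_{3-*}(\tW;N)$ is an isomorphism. For $N=\C$ this is Milnor duality~\cite{Mil68}, and the five lemma gives the unipotent case.

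Milnor's proof applies equally to $\K=\K(\Gamma_k)$, on which deck transformations act semilinearly, provided that $H_*(\tW;\K)$ is finite-dimensional. To check this, recall that a map of free $\C\Gamma_k$--modules is injective if it is injective after augmentation~\cite{Str74}. Apply this to the square submatrices of the boundary maps of $W$ which are nonsingular over $\C(t)$. It shows that the ranks of these boundary maps over the skew field $\K(t)$ are at least their ranks over $\C(t)$. Hence $H_*(W;\K(t))=0$. Thus $H_*(\tW;\K)=H_*(W;\K[t^{\pm1}])$ is a finitely generated torsion module over a skew Laurent polynomial ring, and so has finite dimension.
\end{proof}

Since $[F]=0$ in $H_2(\tW)$, the lemma shows in particular that the kernel of $H_1(F;\Q)\to H_1(\tW;\Q)$ is isotropic.

\section{Twisted cohomology of the fiber}\label{sec:twisted}

In this section, $\Pi$ is an extension of $\Z$ by a rational nilpotent group $\Gamma$, and $\K=\K(\Gamma)$. We compute in the skew Laurent polynomial ring generated by $\K$ and $\Pi$. Fix $t_0\in\Pi$ of degree one, and let an element $p\in\Pi$ of degree $n$ act on $\K$ by $x\mapsto pxt_0^{-n}$.

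Let $M$ be the mapping torus of a nonresonant homeomorphism $\varphi$ of a surface of genus $g$. Let $\Phi\subset\pi_1M$ be the fiber group and $H=H_1(\Phi;\Q)$. We call a homomorphism $f\colon\pi_1M\to\Pi$ \emph{admissible} if it commutes with the projections to $\Z$ and injects $H$ into $\Gamma^{\ab}$. Set
\[\M(f)=H^1(\Phi;\K).\]
This is a right $\K$--vector space with a semilinear action of $\pi_1M/\Phi=\Z$. By Lemma~\ref{lem:nonresonant}(1), admissibility survives \emph{passing to a power}, that is, replacing $\Z$ by a subgroup of finite index.

We will need coordinates. Present $\Phi$ with generators $x_1,\dots,x_{2g}$ and relator $r=[x_1,x_2]\cdots[x_{2g-1},x_{2g}]$. Both $x_1-1$ and the Fox derivative $\partial r/\partial x_2$ map to $x_1-1\neq0$ in $\C[H]$, so they are invertible in $\K$. Each class in $\M(f)$ therefore has a unique cocycle $\xi$ with $\xi(x_1)=0$, and the values $\xi(x_3),\dots,\xi(x_{2g})$ are arbitrary and determine $\xi$. This identifies $\M(f)$ with $\K^d$, where $d=2g-2$. If $t_f$ is the image of a stable letter, the generator of $\Z$ acts by
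\[\xi\longmapsto B\,\xi\,t_0^{-1},\qquad B=Jt_f .\]
The entries of $J^{\pm1}$ are given by Fox calculus. They are rational expressions in $f(\Phi)$, independent of $f$, in which one inverts only elements of $\Z\Phi$ with nonzero image in $\C[H]$.

\begin{lemma}\label{lem:abelian}
Suppose that $f$ identifies $H$ with $\Gamma$. Then $\M(f)$ has no invariant subspace other than $0$ and itself.
\end{lemma}

\begin{proof}
Put $V=H^1(\Phi;\C)$, with intersection form $\omega$. We view $h\in H$ as the function $z\mapsto e^{\langle z,h\rangle}$ on $V$. Lift $\varphi$ to an automorphism of the free group on the $x_i$ which fixes $r$. Crossed homomorphisms on this free group, with values in $\C[H]$, are then $V$--valued functions of $z$. On them, $\varphi$ acts invertibly by
\[(\varphi\xi)(z)=\widetilde J(z)\,\xi(\varphi^{-1}z),\qquad\widetilde J(0)=\varphi .\]
The coboundaries are spanned by a vector $x(z)=z+O(|z|^2)$. The cocycles of $\Phi$ form the kernel of a covector $\pm\omega(z,\cdot)+O(|z|^2)$.

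Suppose that there is an invariant subspace of dimension $k$, with $0<k<2g-2$. Its preimage in the space of cocycles has a Pl\"ucker vector $p(z)\in\Lambda^{k+1}V$. We may take the coordinates of $p$ to be coprime elements of $\C[H']$, for some $\varphi$--invariant lattice $H'\subset H$. Since this ring is factorial, $\varphi p=\epsilon p$ for a unit $\epsilon$. Let $c=\epsilon(0)$. The relation $p\wedge x=0$ shows that $p(0)=0$.

Choose eigenvectors $e_i\in V$, for $i=\pm1,\dots,\pm g$, with eigenvalues $\lambda_i$, where $\lambda_{-i}=\lambda_i^{-1}$. By irreducibility, $h\mapsto\langle e_i,h\rangle$ is injective on $H$. Hence no nonzero element of $\C[H]$ vanishes on the line $\C e_i$, and we can write
\[p(se_i)=s^{m_i+1}p_i+O(s^{m_i+2}),\qquad p_i\neq0,\quad m_i\geq0 .\]
The vector $p_i$ is decomposable. The subspace it defines contains $e_i$ and lies in $e_i^\perp$. Moreover $\varphi p_i=c\lambda_i^{m_i+1}p_i$, so this subspace is spanned by $e_i$ and by vectors $e_j$, for $j$ in a set $S_i$ disjoint from $\{i,-i\}$. Thus
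\[c=\lambda_i^{-m_i}\prod_{j\in S_i}\lambda_j .\]
Compare this equation for $i$ and $-i$. Multiplicative independence gives $m_i+m_{-i}=0$, so $m_i=0$.

Therefore the linear term of $p$ is nonzero. It is killed by $\wedge z$, so by exactness of the Koszul complex it equals $q\wedge z$ for some $q\in\Lambda^kV$. It is also decomposable, and it is killed by contraction $\iota_z$ with $\omega(z,\cdot)$. So $z\wedge\iota_zq=0$ for every $z$. The operators $z\wedge\iota_z$ span the action of $\mathfrak{sp}(V)$ on $\Lambda^kV$, so $q$ is $\mathrm{Sp}(V)$--invariant. For $z\neq0$, the vector $q\wedge z$ now defines a $k$--dimensional subspace of $z^\perp/z$ which is invariant under the stabilizer of $z$. That stabilizer acts irreducibly on $z^\perp/z$, a contradiction.
\end{proof}

Now let $f_1$ and $f_2$ be admissible homomorphisms to $\Pi$, possibly from different mapping tori, with matrices $B_1$ and $B_2$. An \emph{intertwiner} is a nonzero matrix $Z$ over $\K$ such that
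\begin{equation}\label{eq:intertwiner}
ZB_1=cB_2Z\qquad\text{for some }c\in\C^\times .
\end{equation}
Any nonzero $\K$--linear equivariant map $\M(f_1)\to\M(f_2)$ is an intertwiner. We give two ways of simplifying $\Gamma$.

\begin{lemma}\label{lem:specialize}
Replace $\Pi$ by $\Pi/[\Gamma,\Gamma]$. If $\M(f)$ had an invariant subspace of dimension $k$, then it still has one. If $f_1$ and $f_2$ had an intertwiner, then they still have one.
\end{lemma}

\begin{proof}
By induction, it suffices to divide by the last nontrivial term $C\subset[\Gamma,\Gamma]$ of the lower central series. This is a $\Q$--vector space, central in $\Gamma$. Choose a basis $z_1,\dots,z_m$ of $C\otimes\C$ in which the action of $t_0$ is triangular. Embed $\C[C]$ in $\C[[z_1,\dots,z_m]]$ by the exponential. Order monomials by degree, and then lexicographically in the direction for which $t_0$ sends each monomial to a nonzero multiple of itself plus larger monomials. Taking the smallest monomial defines a $t_0$--invariant valuation $v$ on the fraction field $\C(C)$. Its residue field is $\C$, and on $\C[C]$ the residue map is the augmentation.

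Extend $v$ to $\C\Gamma=\bigoplus_{\gamma\in\Gamma/C}\C[C]\gamma$ by taking the minimum over the coefficients. The extension is multiplicative because $\C[\Gamma/C]$ is a domain. It therefore gives a $\Pi$--invariant valuation on $\K$, with residue field $\K(\Gamma/C)$ and with the same value group as $\C(C)$. The matrices $J^{\pm1}$ are integral for $v$, and they reduce to the corresponding matrices for $\Gamma/C$.

The integral points of an invariant subspace reduce to an invariant subspace of the same dimension. Given an intertwiner, divide it by an element $u\in\C(C)$ so that it is integral with nonzero reduction. This multiplies the scalar in \eqref{eq:intertwiner} by $(t_0ut_0^{-1})/u$ or its inverse, which has residue in $\C^\times$. Now reduce the equation.
\end{proof}

\begin{lemma}\label{lem:descend}
Let $\Gamma'\subset\Gamma$ be a rational nilpotent subgroup which is normal in $\Pi$, contains $[\Gamma,\Gamma]$, and contains the images of both fiber groups. Suppose that $f_1$ and $f_2$ have an intertwiner. After passing to a power and conjugating $f_2$ by an element of $\Gamma$, both maps are admissible homomorphisms to a common extension of $\Z$ by $\Gamma'$, and they have an intertwiner over $\K(\Gamma')$.
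\end{lemma}

\begin{proof}
The field $\K$ is the fraction field of a crossed product of $\K(\Gamma')$ with $E=\Gamma/\Gamma'$. Each injective homomorphism $\psi\colon E\to\R$ orders $E$, and so assigns to the intertwiner $Z$ a nonzero leading term $Z_\psi$. It has the form $\gamma Z'$, where $\gamma\in\Gamma$ and $Z'$ is a matrix over $\K(\Gamma')$. The leading term of a fraction is a term of the numerator divided by a term of the denominator. So only finitely many matrices $Z_\psi$ occur as $\psi$ varies.

The map $Z\mapsto cB_2ZB_1^{-1}$ fixes $Z$. Since each $J$ has entries in $\K(\Gamma')$, this map carries leading terms for $\psi$ to leading terms for $\psi\circ t_0^{-1}$. Hence it permutes the $Z_\psi$, and for some $n\geq1$ we have
\[Z'B_1^n=c^n(\gamma^{-1}B_2\gamma)^nZ' .\]
Comparing cosets gives $t_{f_1}^n\in\Gamma'\gamma^{-1}t_{f_2}^n\gamma$. So the subgroup generated by $\Gamma'$ and $t_{f_1}^n$ is the required extension, and $Z'$ is an intertwiner for $f_1$ and $\gamma^{-1}f_2\gamma$. Admissibility holds because the map from $H$ to $\Gamma^{\ab}$ factors through $(\Gamma')^{\ab}$.
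\end{proof}

\begin{proposition}\label{prop:simple}
For every admissible $f$, the space $\M(f)$ has no invariant subspace other than $0$ and itself.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:specialize}, we may assume that $\Gamma$ is abelian. Put $E=\Gamma/H$. Take a Pl\"ucker vector of an invariant subspace, and take its leading coefficient with respect to an injective $\psi\colon E\to\R$. This is the Pl\"ucker vector of a subspace of $\K(H)^d$ of the same dimension. As in Lemma~\ref{lem:descend}, finitely many subspaces arise in this way, and the monodromy permutes them. Apply Lemma~\ref{lem:abelian} to a power which fixes one.
\end{proof}

\begin{proposition}\label{prop:conjugate}
If admissible homomorphisms $f_1$ and $f_2$ have an intertwiner, then the rational closures of $f_1(\Phi_1)$ and $f_2(\Phi_2)$ are conjugate in $\Gamma$.
\end{proposition}

\begin{proof}
We first show that the images $H_1,H_2\subset\Gamma^{\ab}$ coincide. Otherwise $H_1\cap H_2=0$, since both are simple modules. By Lemmas~\ref{lem:specialize} and~\ref{lem:descend}, we may then assume that $\Gamma=H_1\oplus H_2$. The intertwiner is a rational matrix function $Z(\chi_1,\chi_2)$ of characters $\chi_i$ of invariant lattices in $H_i$.

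Torsion characters are Zariski dense. Choose a torsion character $\chi_2$ with $\chi_2(x_1)\neq1$ for which $Z_0=Z(\cdot,\chi_2)$ is defined and nonzero. Pass to a power which fixes $\chi_2$. The matrix $J$ for $f_2$ then specializes to a constant matrix $J_0$, which describes the monodromy on $H^1(\Phi_2;\C_{\chi_2})$. By \eqref{eq:intertwiner}, the map $Z_0$ carries the action on $H^1(\Phi_1;\K(H_1))$ to the semilinear action given by $J_0$, up to a scalar. Pull back a complete flag of $J_0$--invariant complex subspaces by $Z_0$. We obtain a chain of invariant subspaces, running from $\ker Z_0$ to the whole space, whose dimensions increase by at most one at each step. Since $Z_0\neq0$ and the whole space has dimension at least two, this contradicts Lemma~\ref{lem:abelian}.

Now we use induction on $\dim\Gamma$. If $H_1=H_2$ is all of $\Gamma^{\ab}$, then both rational closures equal $\Gamma$. If not, let $\Gamma'$ be the preimage of $H_1$. Apply Lemma~\ref{lem:descend}, and then the inductive hypothesis to $\Gamma'$.
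\end{proof}

\section{Correspondences between character varieties}\label{sec:characters}

We use the notation of Proposition~\ref{prop:facts}.

\begin{lemma}\label{lem:geometry}
\leavevmode
\begin{enumerate}
\item Every prime divisor of $\X$ has a positive multiple which is the divisor of a regular function.
\item Every neighborhood of the trivial representation in $R$ contains a connected open set $\mathcal N\subset R^{\irr}$ such that $\pi_1\mathcal N\to\pi_1\X^{\irr}$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the surface relation as $[\alpha,\beta]=c(y)$, where $y\in Y=\SL(\C)^{2g-2}$ and $c$ is a product of $g-1$ commutators. Let $p\colon R\to Y$ be the projection, and put $\tau=\tr c$. The commutator map is onto, and it is a submersion at noncommuting pairs. So $p$ is a submersion wherever $c\neq1$.

When $c\neq\pm1$, the fiber of $p$ is irreducible of dimension three. Indeed, if $\tau\neq2$, then the traces of $\alpha$, $\beta$ and $\alpha\beta$ make the fiber a principal bundle over the smooth locus of the surface
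\[S_\tau\colon\quad a_1^2+a_2^2+a_3^2-a_1a_2a_3=\tau+2 .\]
The structure group is the centralizer of $c$ modulo $\pm1$, which is connected. If $\tau=2$, then $\alpha$ and $\beta$ lie in the Borel subgroup containing $c$. For fixed eigenvalues, not both $\pm1$, their off-diagonal entries satisfy one inhomogeneous linear equation.

(1) We use the following remark repeatedly. Suppose that a dominant morphism of smooth varieties has irreducible fibers of constant dimension. If the base and the generic fiber have torsion class groups, then so does the total space. Recall also that a smooth affine curve of genus zero has torsion class group.

Let $k=\C(Y)$. Since $c$ is a submersion at some point where it is nontrivial and unipotent, $\tau-2$ vanishes to first order along a divisor of $Y$. So $\tau-2$ is not a square in $k(\sqrt{\tau+2})$. Project $S_\tau$, as a surface over $k$, to the $a_1$--line. The fibers are affine conics, which degenerate only for $a_1^2=4$ and $a_1^2=\tau+2$. The two lines in such a fiber are defined only after adjoining $\sqrt{\tau-2}$, so every fiber is irreducible. Thus $S_\tau$ has torsion class group, and so does the generic fiber of $p$. Since $Y$ is factorial, so does $p^{-1}\{c\neq\pm1\}$.

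The locus $c=-1$ has codimension three in $R$. The locus $c=1$ has codimension two if $g\geq3$. If $g=2$, it is the product of two copies of the irreducible variety of commuting pairs, and its intersection with $R^{\irr}$ is the zero set of $\tau-2$. In either case, $R^{\irr}$ has torsion class group.

Given a prime divisor $D\subset\X$, a multiple of its preimage in $R^{\irr}$ is therefore the divisor of a regular function. That function is invariant under conjugation, because $\SL(\C)$ has no nonconstant units. It descends to $\X^{\irr}$, and extends to $\X$ by normality.

(2) For general $\tau$, the surface $S_\tau$ is simply connected. To see this, apply Lemma~\ref{lem:nori} to the projection to the $a_1$--line, and note that the loop in the general fiber $\C^\times$ contracts in a nodal fiber. So the fundamental group of a general fiber of $p$ is generated by the circle obtained by conjugating $(\alpha,\beta)$ by the compact part of the centralizer of $c$.

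Let $Y^{\irr}\subset Y$ consist of the irreducible tuples. If $g\geq3$, its complement has codimension at least three, so it is simply connected. If $g=2$, its complement is the irreducible divisor $\tau=2$, and $Y^{\irr}$ is a principal $\mathrm{PGL}_2(\C)$--bundle over $\C^3\setminus S_2$. The latter has fundamental group $\Z$, by Lemma~\ref{lem:nori} applied to $\tau$. Thus $\pi_1Y^{\irr}$ is abelian. As $Y$ is simply connected, this group is generated by a meridian of the divisor.

Put $X=p^{-1}(Y^{\irr})$. By Lemma~\ref{lem:nori}, $\pi_1X$ is generated by the circle in any general fiber, together with a lift of any meridian when $g=2$. These loops can be chosen arbitrarily close to the trivial representation. For the circle, start at a general $\mathrm{SU}(2)$--representation near the trivial one. For the meridian, use a local section of $p$ at a nearby upper triangular representation with $c\neq1$. Since $R$ is normal, the trivial representation has arbitrarily small neighborhoods whose intersection $\mathcal N$ with $X$ is connected. Then $\pi_1\mathcal N$ surjects onto $\pi_1X$, which surjects onto $\pi_1R^{\irr}$ and hence onto $\pi_1\X^{\irr}$.
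\end{proof}

\begin{proposition}\label{prop:divisors}
No prime divisor of $\X$ is periodic under a nonresonant homeomorphism $\varphi$.
\end{proposition}

\begin{proof}
A unit of $\C[\X]$ has a holomorphic logarithm near the trivial representation. By Lemma~\ref{lem:geometry}(2), it has one on all of $\X^{\irr}$, so it is constant. Suppose that $\varphi^n$ preserves a prime divisor $D$, and let $f$ be a regular function whose divisor is a positive multiple of $D$. Then $f\circ\varphi^n$ is a constant multiple of $f$. Expand $f$ in the basis of Proposition~\ref{prop:facts}(3). The finitely many multicurves which occur are permuted by $\varphi^n$. By Lemma~\ref{lem:nonresonant}(2), only the empty multicurve occurs. So $f$ is constant, a contradiction.
\end{proof}

\begin{proposition}\label{prop:graph}
For $j=1,2$, let $\varphi_j$ be a nonresonant homeomorphism of $F_j$. Let $\LL\subset\X_1\times\X_2$ be an irreducible closed subvariety, invariant under $(\varphi_1,\varphi_2)$, whose two projections are dominant and generically finite. Suppose that each inclusion $\C[\X_j]\to\widehat\OO_j$ extends to an embedding of $\C[\LL]$. Then $\LL$ is the graph of an isomorphism $\X_1\to\X_2$.
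\end{proposition}

\begin{proof}
Consider the prime divisors of $\X_1$ along which $\C[\LL]$ is not integral over the local ring, or along which the field extension $\C(\LL)/\C(\X_1)$ ramifies. There are finitely many, and $\varphi_1$ permutes them. By Proposition~\ref{prop:divisors}, there are none. Since $\X_1$ is normal, $\LL$ is finite over $\X_1$. By purity of the branch locus, the normalization of $\LL$ restricts to a connected covering space of $\X_1^{\irr}$.

The embedding of $\C[\LL]$ in the normal domain $\widehat\OO_1$ extends to the normalization. Its image consists of algebraic, hence convergent, germs. So the covering has a section after pulling back to a small set $\mathcal N$ as in Lemma~\ref{lem:geometry}(2). It therefore has degree one. Thus $\LL\to\X_1$ is finite and birational, and so is an isomorphism. The same applies to $\LL\to\X_2$.
\end{proof}

\section{Null-cobordisms of mapping tori}\label{sec:cobordisms}

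We now prove Theorem~\ref{thm:cobordism}, using the notation of Lemma~\ref{lem:duality}. Let $F_a$ be the components of $F$, oriented so that $\sum_a[F_a]=\partial\nu$. Choose base paths, giving homomorphisms $\Phi_a=\pi_1F_a\to\pi$. Until the final paragraph of this section, we replace $W$ by a finite cyclic cover so that $t$ preserves every component of $\partial\tW$. It then acts on $F_a$ by a nonresonant homeomorphism $\varphi_a$.

\begin{proposition}\label{prop:pairing}
Each $H_1(F_a;\Q)$ injects into $H_1(\tW;\Q)$, and there is exactly one index $a'\neq a$ with the same image. For every $k$, the rational closures of the images of $\Phi_a$ and $\Phi_{a'}$ are conjugate in $\Gamma_k$.
\end{proposition}

\begin{proof}
The kernel of $H_1(F_a;\Q)\to H_1(\tW;\Q)$ is invariant and isotropic, so it is zero by irreducibility. If three components had the same image, of dimension $2g$, then the sum of their first homology groups would contain an isotropic subspace of dimension $4g$. This is impossible in dimension $6g$.

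Fix $k$. The map $\pi_1W\to\Gamma_k\rtimes\Z$ is admissible on each boundary component. Let $\K=\K(\Gamma_k)$ and $\M_a=H^1(F_a;\K)$, and let $L\subset\bigoplus_a\M_a$ be the image of $H^1(\tW;\K)$. This is an invariant subspace. By universal coefficients, $L$ projects to zero in $\M_a$ if and only if $H_1(F_a;\K)\to H_1(\tW;\K)$ vanishes. By Lemma~\ref{lem:duality}, this happens if and only if $\M_a\subset L$. The two conditions are incompatible, so neither holds.

By Proposition~\ref{prop:simple}, each $\M_a$ is a simple module, so $L$ is a sum of simple modules. One of these projects isomorphically to $\M_a$. It is not $\M_a$ itself, so it also projects isomorphically to some $\M_b$ with $b\neq a$. By Proposition~\ref{prop:conjugate}, the rational closures for $a$ and $b$ are conjugate. In particular, $b$ has the same image in homology as $a$. So $b=a'$ is unique and independent of $k$.
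\end{proof}

Fix $a$, and choose a set $I$ of indices which contains $a$ and exactly one member of each pair $\{b,b'\}$.

\begin{lemma}\label{lem:surjective}
For every unipotent module $N$, the map $H^1(\pi;N)\to\bigoplus_{b\in I}H^1(\Phi_b;N)$ is surjective.
\end{lemma}

\begin{proof}
Dually, we must show that $\bigoplus_{b\in I}H_1(F_b;N^*)\to H_1(\tW;N^*)$ is injective. By Lemma~\ref{lem:duality}, an element of the kernel is dual to the restriction of a class $\xi\in H^1(\pi;N^*)$ which vanishes on $\Phi_{b'}$ for every $b\in I$. The class $\xi$ defines a unipotent affine action of $\pi$, which factors through some $\Gamma_k$. Its vanishing on $\Phi_{b'}$ means that this subgroup fixes a point. Then its rational closure fixes a point, and by Proposition~\ref{prop:pairing} so does $\Phi_b$. Hence $\xi$ vanishes on all of $F$.
\end{proof}

Let $\mathcal P$ be the set of homomorphisms $\pi\to\SL(\C[[s]])$ which are trivial modulo $s$, and trivial on $\Phi_b$ for all $b\neq a,a'$.

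\begin{proposition}\label{prop:extend}
Every homomorphism $\rho_s\colon\Phi_a\to\SL(\C[[s]])$ which is trivial modulo $s$ extends to an element of $\mathcal P$.
\end{proposition}

\begin{proof}
For an Artinian local $\C$--algebra $(A,\mathfrak m_A)$, consider the pairs $(\sigma,\rho)$ such that $\sigma\in\mathfrak m_A$, and $\rho\colon\pi\to\SL(A)$ is trivial modulo $\mathfrak m_A$, equals $\rho_\sigma$ on $\Phi_a$, and is trivial on $\Phi_b$ for $b\in I\setminus\{a\}$. Any such $\rho$ factors through some $\Gamma_k$, and is determined by its values on a fixed finite set spanning $H_1(\pi;\Q)$. So this functor is represented by a complete Noetherian local ring $(\OO,\mathfrak m)$, with a universal pair $(\sigma,\rho)$.

Take $A=\OO/\mathfrak m^n$. Derivations $D\colon\OO\to A$ with $D\sigma=1$ correspond to cocycles of $\pi$, with values in the unipotent module $\mathfrak{sl}_2(A)$, which equal $(d\rho_\sigma/d\sigma)\rho_\sigma^{-1}$ on $\Phi_a$ and vanish on $\Phi_b$ for $b\in I\setminus\{a\}$. Lemma~\ref{lem:surjective} gives a cocycle whose restrictions lie in the correct cohomology classes. After adding a coboundary, it is correct on $\Phi_a$. It is then also correct on the other $\Phi_b$, because they act trivially on $\mathfrak{sl}_2(A)$.

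These derivations form an inverse system of nonempty finite-dimensional affine spaces, so the inverse limit is nonempty. We obtain a derivation $D$ of $\OO$ with $D\sigma=1$. Writing $\epsilon\colon\OO\to\C$ for the residue map, the formula
\[f\longmapsto\sum_{n\geq0}\epsilon(D^nf)\,\frac{s^n}{n!}\]
defines a local homomorphism $\OO\to\C[[s]]$ which sends $\sigma$ to $s$. This gives an extension of $\rho_s$ which is trivial on $\Phi_b$ for $b\in I\setminus\{a\}$. By Proposition~\ref{prop:pairing}, it is also trivial on the corresponding $\Phi_{b'}$.
\end{proof}

Each $\rho\in\mathcal P$ gives a $\C[[s]]$--point of $\X_a\times\X_{a'}$. Let $\LL$ be the Zariski closure of all these points. Since $\mathcal P$ is preserved by conjugation by $\pi_1W$, the variety $\LL$ is invariant under $(\varphi_a,\varphi_{a'})$.

\begin{lemma}\label{lem:correspondence}
The variety $\LL$ satisfies the hypotheses of Proposition~\ref{prop:graph}, and it is isotropic for the sum of the two symplectic forms.
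\end{lemma}

\begin{proof}
The elements of $\Gamma_k$ which conjugate the rational closure of $\Phi_{a'}$ to that of $\Phi_a$ form a coset of a rational nilpotent subgroup. Decreasing sequences of such cosets stabilize, so we can choose the conjugating elements compatibly for all $k$. For the same reason, each $\gamma\in\Phi_{a'}$ is then conjugate in $\varprojlim\Gamma_k$ to the image of an element $w_\gamma$ of the Malcev completion of $\Phi_a$. The universal representation $\Phi_a\to\SL(\widehat\OO_a)$ extends to this completion. Let $f_\gamma\in\widehat\OO_a$ be the trace of $w_\gamma$. Then
\[\tr\rho(\gamma)=f_\gamma(\rho|_{\Phi_a})\qquad\text{for all }\rho\in\mathcal P .\]
A nonzero element of the domain $\widehat\OO_a$ is nonzero on some formal arc, and every formal arc has the form $\rho|_{\Phi_a}$ by Proposition~\ref{prop:extend}. Hence sending the trace function of $\gamma$ to $f_\gamma$ defines an algebra homomorphism
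\[\C[\X_a\times\X_{a'}]\longrightarrow\widehat\OO_a .\]
It extends the inclusion of $\C[\X_a]$, and its kernel is the ideal of $\LL$. Thus $\LL$ is irreducible and dominates $\X_a$, and $\C[\LL]$ embeds in $\widehat\OO_a$. The same holds for $a'$, by symmetry.

It remains to bound $\dim\LL$. Choose a finite connected complex $V$ containing $F$, and a map $V\to\tW$ extending the inclusion of $F$ and containing the base paths in its domain, such that $[F]=0$ in $H_2(V)$. The representations $\pi_1V\to\SL(\C)$ which are trivial on $\Phi_b$ for $b\neq a,a'$ form an affine variety. Let $\mathcal Y$ be the closure of its image in $\X_a\times\X_{a'}$, so that $\LL\subset\mathcal Y$. Tangent vectors to this variety give classes $\xi,\eta\in H^1(V;\mathfrak{sl}_2)$ which vanish on the other components of $F$. Therefore
\[\langle\tr(\xi\cup\eta),[F_a]\rangle+\langle\tr(\xi\cup\eta),[F_{a'}]\rangle=\langle\tr(\xi\cup\eta),[F]\rangle=0 .\]
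By generic smoothness, every component of $\mathcal Y$ which meets $\X_a^{\irr}\times\X_{a'}^{\irr}$ is isotropic. The surfaces $F_a$ and $F_{a'}$ have the same genus $g$, so such a component has dimension at most $6g-6$. Hence $\LL$ is one of these components, and both its projections are generically finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cobordism}]
By Lemma~\ref{lem:correspondence} and Proposition~\ref{prop:graph}, $\LL$ is the graph of an isomorphism $\X_a\to\X_{a'}$ which conjugates $\varphi_a$ to $\varphi_{a'}$ and negates the symplectic form. By Proposition~\ref{prop:facts}(4), this isomorphism is induced by a homeomorphism $h\colon F_a\to F_{a'}$, up to the action of $H^1(F_a;\Z/2)$. That action preserves the symplectic form, so $h$ reverses orientation. Moreover, $h\varphi_ah^{-1}=\varphi_{a'}$ in the mapping class group, up to the hyperelliptic involution if $g=2$. In either case $h\varphi_a^2h^{-1}=\varphi_{a'}^2$.

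We now return to the original $W$. The components of $\partial\tW$ over $M_i$ form a $t$--orbit of size $w_i$, and $t^{w_i}$ acts on each by the monodromy of $M_i$. The pairing $a\mapsto a'$ is defined by equality of images in $H_1(\tW;\Q)$, so it commutes with $t$. It therefore induces an involution $i\mapsto i'$ with $w_i=w_{i'}$. Since the pairing has no fixed point, an orbit paired with itself has even size. The monodromies of $M_i$ and $M_{i'}$ have the same characteristic polynomial, as both are represented by $t^{w_i}$ on the common image. We have shown that $h$ conjugates a power of one to the same power of the other. By Lemma~\ref{lem:nonresonant}(3), $h$ conjugates the monodromies themselves. It therefore induces the required homeomorphism $M_i\to M_{i'}$.
\end{proof}

\section{Fibered knots and their satellites}\label{sec:satellites}

If $K$ is fibered, then $M_K$ is the mapping torus of the closed monodromy, whose characteristic polynomial is the Alexander polynomial. For any knot $K$ and any nonzero homomorphism $\pi_1M_K\to\Z$, we have $H_*(M_K;\Q(t))=0$.

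\begin{proof}[Proof of Theorem~\ref{thm:main}]
Perform $0$--surgery along the concordance. This gives a homology cobordism $W$ from $M_K$ to $M_J$ in which the meridians are homologous. As $H_*(W,M_K;\Z)=0$, we have $H_*(W;\Q(t))=0$. Apply Theorem~\ref{thm:cobordism} with $w_1=w_2=1$. The involution must exchange the two boundary components, $-M_K$ and $M_J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:satellites}]
We use a standard cobordism; see, for example,~\cite{CHL09}. Let $P$ be a pattern of winding number $w\neq0$, and let $\eta\subset M_{P(U)}$ be the meridian of its solid torus. Glue $M_{P(U)}\times[0,1]$ to $M_K\times[0,1]$, identifying a neighborhood of $\eta\times\{1\}$ with the surgery solid torus in $M_K\times\{1\}$. The result is a cobordism from $M_{P(U)}\sqcup M_K$ to $M_{P(K)}$. The abelianization of $\pi_1M_{P(K)}$ extends over it. The extension restricts to the abelianization on $M_{P(U)}$, and to $w$ times the abelianization on $M_K$. The cobordism is homotopy equivalent to the union of $M_{P(U)}$ and $M_K$ along a circle of nonzero degree, so it is $\Q(t)$--acyclic by the Mayer--Vietoris sequence. As a special case, we obtain such a cobordism from $M_J\sqcup M_{J'}$ to $M_{J\#J'}$. The exterior of a slice disk is also $\Q(t)$--acyclic.

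Start with the exterior of a slice disk for $\#_iP_i(K_i)$. Attaching the cobordisms above gives a manifold with boundary $\bigsqcup_i(M_{K_i}\sqcup M_{P_i(U)})$. In the same way, a slice disk for $\#_iP_i(U)$ gives a manifold with boundary $\bigsqcup_iM_{P_i(U)}$. Glue the second manifold, with its orientation reversed, to the first. The result $W$ has boundary $\bigsqcup_iM_{K_i}$. It carries an epimorphism $\phi\colon\pi_1W\to\Z$ whose restriction to $M_{K_i}$ is $|w_i|$ times one of the two fibration classes. By the Mayer--Vietoris sequence, $W$ is $\Q(t)$--acyclic. Now apply Theorem~\ref{thm:cobordism}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:independent}]
Suppose that $\sum n_{K,w}P_{K,w}(K)=0$ is a nontrivial relation. The inverse of $P(K)$ is the satellite of $-K$ with the mirrored and reversed pattern, and $M_{-K}=-M_K$. So Theorem~\ref{thm:satellites} applies. Consider a summand with companion $\pm K$ and winding number $w$. Its partner, which may be the summand itself, has the same winding number and a homeomorphic $0$--surgery. It therefore belongs to the same index $(K,w)$, and occurs with the same sign. Thus $M_K\cong-M_K$, contrary to our hypothesis.
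\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:example}]
The fiber of the two-bridge knot $6_2$ is a linear plumbing of four Hopf bands, with cores $c_1,\dots,c_4$. Let $\Sigma$ be the union of the first three bands. Write the monodromy as $\psi_1\psi_2$, where
\[\psi_1=T_{c_4}^{\pm1},\qquad\psi_2=T_{c_3}^{\pm1}T_{c_2}^{\pm1}T_{c_1}^{\pm1}\]
are the appropriate products of Dehn twists. Let $\delta\subset\Sigma$ be the boundary of a neighborhood of $c_2\cup c_3$. Plumb the fourth band along the arc $T_\delta^n(c_4\cap\Sigma)$ instead of $c_4\cap\Sigma$. This gives a genus two fibered knot $K_n$ with monodromy
\[\varphi_n=(T_\delta^n\psi_1)(T_\delta^{-n}\psi_2).\]
Since $\delta$ is separating, the action of $\varphi_n$ on homology is independent of $n$, and hence so is the Seifert form. In particular, $K_n$ is nonresonant and has nonzero signature. So $M_{K_n}$ has no orientation-reversing homeomorphism.

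The classes of the $c_i$ form a basis for the homology of the closed fiber. It follows that $\delta$ meets both $c_1$ and $c_4$ essentially there, so $i(\delta,\psi_j\delta)>0$ for $j=1,2$. Recall from~\cite[Proposition 3.4]{FM12} that
\[\bigl|\,i(T_\delta^n\alpha,\beta)-|n|\,i(\alpha,\delta)\,i(\delta,\beta)\bigr|\leq i(\alpha,\beta).\]
Therefore, for large $n$, each of the two factors of $\varphi_n$ preserves a fixed small projective neighborhood of $\delta$ in the space of measured laminations. On this neighborhood, it multiplies lengths by at least $Cn$, with $C>0$ independent of $n$. Thus the stretch factors of the closed monodromies tend to infinity. Since $b_1(M_{K_n})=1$, the stretch factor is determined by $M_{K_n}$. After passing to a subsequence, the $M_{K_n}$ are pairwise non-homeomorphic. Apply Corollary~\ref{cor:independent} with the $(p,1)$--cabling patterns.
\end{proof}

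\begin{thebibliography}{DHMS22}

\bibitem[AT16]{AT16} T.~Abe and K.~Tagami, \emph{Fibered knots with the same $0$-surgery and the slice-ribbon conjecture}, Math. Res. Lett. \textbf{23} (2016).

\bibitem[Bak16]{Bak16} K.~Baker, \emph{A note on the concordance of fibered knots}, J. Topol. \textbf{9} (2016).

\bibitem[BHS26]{BHS26} J.~Baldwin, J.~Hanselman, and S.~Sivek, \emph{Ribbon concordance and fibered predecessors, II: the general case}, arXiv:2602.21109.

\bibitem[BS23]{BS23} G.~Bellamy and T.~Schedler, \emph{Symplectic resolutions of character varieties}, Geom. Topol. \textbf{27} (2023).

\bibitem[Bon83]{Bon83} F.~Bonahon, \emph{Ribbon fibred knots, cobordism of surface diffeomorphisms and pseudo-Anosov diffeomorphisms}, Math. Proc. Cambridge Philos. Soc. \textbf{94} (1983).

\bibitem[CL09]{CL09} S.~Cantat and F.~Loray, \emph{Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation}, Ann. Inst. Fourier \textbf{59} (2009).

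\bibitem[CG83]{CG83} A.~Casson and C.~Gordon, \emph{A loop theorem for duality spaces and fibred ribbon knots}, Invent. Math. \textbf{74} (1983).

\bibitem[CM12]{CM12} L.~Charles and J.~March\'e, \emph{Multicurves and regular functions on the representation variety of a surface in $SU(2)$}, Comment. Math. Helv. \textbf{87} (2012).

\bibitem[Che20]{Che20} W.~Chen, \emph{An infinite-rank summand from iterated Mazur pattern satellite knots}, preprint (2020).

\bibitem[CHL09]{CHL09} T.~Cochran, S.~Harvey, and C.~Leidy, \emph{Knot concordance and higher-order Blanchfield duality}, Geom. Topol. \textbf{13} (2009).

\bibitem[CK08]{CK08} T.~Cochran and T.~Kim, \emph{Higher-order Alexander invariants and filtrations of the knot concordance group}, Trans. Amer. Math. Soc. \textbf{360} (2008).

\bibitem[COT03]{COT03} T.~Cochran, K.~Orr, and P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. \textbf{157} (2003).

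\bibitem[DHMS22]{DHMS22} I.~Dai, M.~Hedden, A.~Mallick, and M.~Stoffregen, \emph{Rank-expanding satellites, Whitehead doubles, and Heegaard Floer homology}, arXiv:2209.07512.

\bibitem[FM12]{FM12} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FPR19]{FPR19} P.~Feller, J.~Park, and A.~Ray, \emph{On the Upsilon invariant and satellite knots}, Math. Z. \textbf{292} (2019).

\bibitem[Gol84]{Gol84} W.~Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984).

\bibitem[HPC21]{HPC21} M.~Hedden and J.~Pinz\'on-Caicedo, \emph{Satellites of infinite rank in the smooth concordance group}, Invent. Math. \textbf{225} (2021).

\bibitem[Kaw92]{Kaw92} Y.~Kawamata, \emph{Unobstructed deformations: a remark on a paper of Z.~Ran}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem[Kaw76]{Kaw76} A.~Kawauchi, \emph{$\widetilde H$-cobordism, I}, Osaka J. Math. \textbf{13} (1976).

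\bibitem[KM26]{KM26} M.~Kegel and K.~Motegi, \emph{Non-concordant knots with the same trace}, arXiv:2611.15340.

\bibitem[MS21]{MS21} J.~March\'e and C.-L.~Simon, \emph{Automorphisms of character varieties}, Ann. H. Lebesgue \textbf{4} (2021).

\bibitem[MP18]{MP18} A.~N.~Miller and L.~Piccirillo, \emph{Knot traces and concordance}, J. Topol. \textbf{11} (2018).

\bibitem[Mil68]{Mil68} J.~Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.

\bibitem[Miy94]{Miy94} K.~Miyazaki, \emph{Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. \textbf{341} (1994).

\bibitem[Nis96]{Nis96} K.~Nishioka, \emph{Mahler functions and transcendence}, Lecture Notes in Math. 1631, Springer, 1996.

\bibitem[Nor83]{Nor83} M.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983).

\bibitem[PS00]{PS00} J.~Przytycki and A.~Sikora, \emph{On skein algebras and $Sl_2(\C)$-character varieties}, Topology \textbf{39} (2000).

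\bibitem[Sim94]{Sim94} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES \textbf{80} (1994).

\bibitem[Str74]{Str74} R.~Strebel, \emph{A homological approach to the derived series of a group}, Comment. Math. Helv. \textbf{49} (1974).

\bibitem[Yas15]{Yas15} K.~Yasui, \emph{Corks, exotic $4$-manifolds and knot concordance}, arXiv:1505.02551.

\end{thebibliography}
\end{document}
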